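\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\title{Nonholonomic metrics having common geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Theorem 1 classifies pairs of sub-Riemannian metrics with the same unparametrized geodesics. It holds near every point of every smooth bracket-generating distribution: the pair is glued from a Riemannian pair and from nonholonomic factors on which the two metrics are proportional. This proves the conjectures of Jean, Maslovskaya and Zelenko that the theorems of Levi-Civita and Eisenhart extend to sub-Riemannian geometry, and it gives Weyl's theorem for all distributions (Corollaries 1, 2). It also follows (Corollary 4) that a closed nonholonomic manifold is geodesically rigid unless its universal cover is a product.

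Theorem 2 concerns sub-Finsler metrics, which need not be reversible or strictly convex. On contact distributions, on distributions of rank two, and on generic distributions of corank at least two, such a metric has the geodesics of a sub-Riemannian metric only if it is a multiple of that metric plus a closed 1-form. In particular, there are no essentially Berwald metrics in these cases.
\end{abstract}

\section{Definitions and results}

Let $M$ be a connected smooth manifold of dimension $n$, and let $D\subseteq TM$ be a smooth distribution of rank $m\ge 2$. Throughout the paper $D$ is \emph{bracket-generating}: the iterated brackets of its sections span every tangent space. We call $D$ \emph{nonholonomic} if $m<n$.

A \emph{sub-Finsler metric} is a function $F:D\to\R_{\ge0}$ which is smooth outside the zero section and whose restriction to each $D_x$ is positively homogeneous of degree one, convex, and positive on nonzero vectors. As in \cite{Ma}, neither strict convexity nor reversibility is part of the definition.

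\begin{example}[Sub-Riemannian metric]
A smooth field $g$ of scalar products on $D$ gives the sub-Finsler metric $|v|_g=\sqrt{g(v,v)}$. For $D=TM$ this is a Riemannian metric.
\end{example}

Geodesics are defined by the Pontryagin maximum principle, see \cite{ABB}. Take a local frame $X_1,\dots,X_m$ of $D$ and regard $F$ as a function of $x$ and of the components $u_a$ of a vector in this frame. Let $\gamma$ be a smooth regular curve with $\dot\gamma=\sum u_aX_a$. A \emph{lift} of $\gamma$ is a covector field $p$ along $\gamma$ such that, for a constant $\nu\in\{0,1\}$ and all vector fields $Z$,
\begin{equation}\label{lift}
p(X_a)=\nu\,\frac{\partial F}{\partial u_a},\qquad
\frac{d}{dt}\,p(Z)=\sum_b u_b\,p([X_b,Z])+\nu\,Z(F).
\end{equation}
The lift is \emph{normal} if $\nu=1$, and \emph{abnormal} if $\nu=0$ and $p\ne0$. These conditions do not depend on the frame or on the parametrization. A curve is an \emph{$F$-geodesic} if locally it has a normal or an abnormal lift. The abnormal geodesics depend on $D$ only.

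A sub-Riemannian metric $g$ is \emph{geodesically equivalent} to $F$ if every normal $g$-geodesic is an $F$-geodesic. It is \emph{affine equivalent} to $F$ if, in addition, $F(\dot\gamma)/|\dot\gamma|_g$ is constant along each normal $g$-geodesic. We call $g$ \emph{geodesically rigid} if the only sub-Riemannian metrics to which it is geodesically equivalent are its constant multiples.

By Theorem 1 of Matveev \cite{Ma}, which extends a result of Szab\'o \cite{Sz}, every Berwald metric has the parametrized geodesics of a Riemannian metric. Unlike the usual definition of a Berwald metric, this property does not refer to a connection. So we call a sub-Finsler metric \emph{Berwald} if some sub-Riemannian metric is affine equivalent to it, and \emph{essentially Berwald} if moreover it is not sub-Riemannian.

\begin{example}[Product]\label{product}
On the product of two sub-Riemannian manifolds put $F(v_1,v_2)=\Phi(|v_1|,|v_2|)$, where $\Phi$ is a smooth norm on $\R^2$, even in each argument. If $(p_1,p_2)$ is a normal lift of a unit speed geodesic of $g_1+g_2$, then the speeds $|v_i|$ are constant. Multiplying $p_i$ by the constant $\partial_i\Phi/|v_i|$ (by zero if $v_i=0$) we get a normal lift for $F$. Hence $F$ is Berwald.
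\end{example}

A pair of sub-Riemannian metrics $g,\bar g$ on $D$ is conveniently described by $g$ and by the positive $g$-selfadjoint operator $L:D\to D$ which is uniquely determined by
\begin{equation}\label{L}
\bar g(\cdot,\cdot)=\frac{1}{\det L}\,g(L^{-1}\cdot,\cdot).
\end{equation}

\begin{example}[Glued pair]\label{glued}
Let $g_0,\bar g_0$ be geodesically equivalent Riemannian metrics on a manifold $M_0$, which may be a point, and let $L_0$ be their operator. Let $(M_i,D_i,g_i)$, $i=1,\dots,k$, be arbitrary nonholonomic sub-Riemannian manifolds. Choose distinct positive constants $c_1,\dots,c_k$ which are nowhere eigenvalues of $L_0$. On $M_0\times M_1\times\dots\times M_k$ put
\begin{equation}\label{glue}
\begin{gathered}
D=TM_0\oplus D_1\oplus\dots\oplus D_k,\qquad
L=L_0\oplus c_1\mathrm{Id}\oplus\dots\oplus c_k\mathrm{Id},\\
g=g_0+\sum_{i=1}^k|\det(L_0-c_i)|\,g_i,
\end{gathered}
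\end{equation}
and define $\bar g$ by \eqref{L}.
\end{example}

For $D=TM$ the basic facts about metrics with common geodesics are classical. Levi-Civita \cite{LC} found the local form of such pairs, Eisenhart \cite{Ei} showed that affine equivalence comes from products, and Weyl \cite{We} showed that conformal metrics with common geodesics are homothetic. The study of Berwald metrics in \cite{Ma} rests on the same tools as these results, namely the holonomy group and a linear PDE for $L$. Both require the Levi-Civita connection, which a nonholonomic metric does not have.

The sub-Riemannian problem was taken up by Zelenko \cite{Ze}, who solved it for contact and quasi-contact distributions. Jean, Maslovskaya and Zelenko \cite{JMZ1} proved that a nonconformal pair gives a quadratic integral and a splitting of the nilpotent approximation of $D$. They deduced generic rigidity, and conjectured that the theorems of Levi-Civita and Eisenhart hold for all distributions near generic points. Weyl's theorem was proved in \cite{JMZ2} under an assumption on complex abnormal extremals. Eisenhart's theorem was proved by Lin and Zelenko \cite{LZ} for distributions of step two with ad-surjective Tanaka symbol. These are the most general earlier results known to us.

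We prove the following two theorems.

\begin{Th}\label{main}
A sub-Riemannian metric $g$ on $(M,D)$ is geodesically equivalent to a sub-Riemannian metric $\bar g$ if and only if every point of $M$ has a neighbourhood on which $g,\bar g$ is a glued pair \eqref{glue}. The constants $c_i$, the dimensions of the $M_i$ and the ranks of the $D_i$ are the same for all points.
\end{Th}

\begin{remark}
There is no restriction on the step of $D$, on its singular points or on its abnormal curves, and no analyticity is assumed. The conjectured form near generic points is Proposition \ref{generic} below. Theorem \ref{main} also covers the points where eigenvalues of $L$ collide, and shows that collisions occur only inside the Riemannian factor.
\end{remark}

Let $D_x^\perp\subset T_x^*M$ be the annihilator of $D_x$. Each $\eta\in D_x^\perp$ defines a skew-symmetric operator $J_\eta$ on $D_x$ by $g(J_\eta X,Y)=\eta([X,Y])$. Denote by $K_x$ the group generated by all $\exp J_\eta$.

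\begin{Th}\label{finsler}
Let $g$ be a sub-Riemannian metric on $(M,D)$. Assume that $D$ is contact, or that $K_x$ is transitive on the unit sphere of $D_x$ for a dense set of points $x$. Then $g$ is geodesically equivalent to a sub-Finsler metric $F$ if and only if
$$F(v)=\kappa\,|v|_g+\beta(v)$$
with a constant $\kappa>0$ and a closed 1-form $\beta$ on $M$. The equivalence is affine if and only if $\beta=0$.
\end{Th}

The transitivity assumption holds for every metric on a nonholonomic distribution of rank two. It holds for generic $D$ of corank at least two, since two generic elements generate $so(m)$. Theorem \ref{finsler} answers the analogue of Hilbert's 4th problem in these cases. The answer is very different from the Euclidean one, where there are many metrics with straight geodesics, see for instance \cite{Al,Sh}.

\begin{remark}
Example \ref{product} shows that some assumption is needed in Theorem \ref{finsler}. We do not obtain a classification of sub-Finsler metrics on all distributions.
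\end{remark}

\begin{Cor}[Eisenhart's theorem]\label{cor1}
Two sub-Riemannian metrics are affine equivalent if and only if, near every point, $(M,D,g)$ is a direct product with $g=\sum g_j$ and $\bar g=\sum a_jg_j$ for positive constants $a_j$.
\end{Cor}

\begin{Cor}[Weyl's theorem]\label{cor2}
Geodesically equivalent sub-Riemannian metrics which are conformal differ by a constant factor. If $D$ is nonholonomic, it suffices that they are proportional at one point.
\end{Cor}

\begin{Cor}\label{cor3}
Let $D$ be nonholonomic, and suppose that its germ at some point is not a product of distributions on two manifolds of positive dimension. Then every sub-Riemannian metric on $D$ is geodesically rigid.
\end{Cor}

\begin{Cor}\label{cor4}
Let $M$ be a closed manifold whose universal cover is not a product of two manifolds of positive dimension, for example a sphere. Then every sub-Riemannian metric on every nonholonomic distribution on $M$ is geodesically rigid.
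\end{Cor}

\section{Proofs}

The method is to regard the lengths of a common geodesic as functions of both its ends, and to compare their mixed second derivatives. The map $\Psi$ below is the orbital diffeomorphism of \cite{Ze,JMZ1}. The way we get integrals from it follows an idea of Matveev and Topalov \cite{MT}, and identities of the kind in Lemma \ref{brackets} were found in \cite{Ze,JMZ1}. The main new step is Lemma \ref{key}, which controls brackets of all lengths at once.

\subsection{Two length functions and the integrals}\label{windows}

In this subsection $g$ is geodesically equivalent to a sub-Finsler metric $F$.

Put $h(p)=\frac12|p_{|D}|_g^2$ and $\Sigma=\{h=\frac12\}\subset T^*M$. For $p\in\Sigma_x$ let $v=v(p)\in D_x$ be the unit vector dual to $p_{|D}$. The normal lifts of unit speed $g$-geodesics are the trajectories of the Hamiltonian flow of $h$ on $\Sigma$. A dot will denote the derivative along this flow. In a $g$-orthonormal frame we have $u_a=p(X_a)$ and
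\begin{equation}\label{udot}
\dot u_a=\sum_bu_b\,p([X_b,X_a]).
\end{equation}

We use one known fact, the existence and the properties of ample geodesics \cite[Chapters 3, 5, 6]{ABR}.

\medskip\noindent{\bf Fact.} {\it There is an open set $\cA\subset\Sigma$, whose elements are called ample, such that $\cA\cap\Sigma_x$ is dense in $\Sigma_x$ for every $x$, and the following holds. If $p\in\cA$ and $t\neq0$ is sufficiently small, then the segment between the times $0$ and $t$ of the geodesic defined by $p$ is not abnormal, and its ends are not conjugate.}
\medskip

Call a geodesic segment \emph{ample} if its $g$-lift lies in $\cA$. By the Fact, no part of an ample segment is abnormal, so its local $F$-lifts are normal. The difference of two normal $F$-lifts solves \eqref{lift} with $\nu=0$ and therefore vanishes. Hence an ample segment has a unique normal $F$-lift. Its value at the point with $g$-covector $p$ depends on $p$ only. We denote it by $\Psi(p)$. By \eqref{lift},
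\begin{equation}\label{PsiD}
\Psi(p)_{|D}=d_vF ,
\end{equation}
where $d_vF$ is the differential of $F_{|D_x}$ at $v$.

Take a short ample segment from $y_0$ to $x_0$ with nonconjugate ends. It belongs to a smooth family of ample segments joining the points $y$ of a neighbourhood $U$ of $y_0$ to the points $x$ of a neighbourhood $V$ of $x_0$. We call such a family a \emph{window}. Any ample covector can be prescribed at either end of the central segment, and the window can be made arbitrarily small.

In a window, let $q\in\Sigma_y$ and $p\in\Sigma_x$ be the covectors at the ends, and $w=v(q)$, $v=v(p)$ the velocities. Let $\ell(y,x)$ and $\bar\ell(y,x)$ be the $g$-length and the $F$-length of the segment. Since the ends are not conjugate, for fixed $x$ the map $y\mapsto(p,\ell)$ is a local diffeomorphism into $\Sigma_x\times\R$. The same is true for $x\mapsto(q,\ell)$. The first variation formula, which follows directly from \eqref{lift}, gives
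\begin{equation}\label{first}
d_x\ell=p,\qquad d_y\ell=-q,\qquad d_x\bar\ell=\Psi(p),\qquad d_y\bar\ell=-\Psi(q).
\end{equation}
In particular, $\Psi$ is smooth.

Let $R(v)$ be the Hessian of $F_{|D_x}$ at the unit vector $v$, viewed as a $g$-selfadjoint operator on $v^\perp\subset D_x$. The tangent space $T_p\Sigma_x$ is the annihilator $\mathrm{Ann}(v)\subset T_x^*M$. Let $A_p$ be the differential of $\Psi_{|\Sigma_x}$ at $p$. By \eqref{PsiD} and the homogeneity of $F$, the map $A_p$ is an endomorphism of $\mathrm{Ann}(v)$. It preserves $D_x^\perp$ and induces $R(v)$ on $\mathrm{Ann}(v)/D_x^\perp\cong v^\perp$.

\begin{Lemma}\label{integrals}
The eigenvalues of $R(v)$ are constant along normal $g$-geodesics.
\end{Lemma}

{\bf Proof.} In a window consider the mixed derivatives $H(Y,X)=YX\ell$ and $\bar H(Y,X)=YX\bar\ell$, where $Y\in T_yM$, $X\in T_xM$. The form $H$ is a nondegenerate pairing of $T_yM/\R w$ with $T_xM/\R v$. Differentiating \eqref{first} we get
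$$\bar H(Y,\cdot)=A_p\,H(Y,\cdot),\qquad \bar H(\cdot,X)=A_q\,H(\cdot,X).$$
Hence $A_p$ and $A_q$ have the same spectrum. Now fix $y$ and move $x$ along the geodesic, so that $q$ does not change. The eigenvalues of $R(v)$ vary continuously and stay in the finite spectrum of $A_q$, so they are constant. Thus the coefficients of the characteristic polynomial of $R$ have zero derivative along the flow on $\cA$. By density they have zero derivative on $\Sigma$. \qed

\begin{Lemma}\label{continuation}
Let $N$ be an integral of the flow whose restriction to each $T_x^*M$ is a homogeneous polynomial. If $N$ vanishes over a nonempty open subset of $M$, then $N\equiv0$.
\end{Lemma}

{\bf Proof.} Let $W$ be the largest open set over which $N$ vanishes, and let $x_0\in\overline W$. Take a window with $x_0\in V$. For fixed $y\in U$, as $x$ runs through $V\cap W$ the covector $q$ fills an open subset of $\Sigma_y$, and $N(q)=N(p)=0$. Hence $N$ vanishes over $U$. Exchanging the ends, we see that it vanishes over $V$. So $W$ is closed, and $W=M$. \qed

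\subsection{Proof of Theorem \ref{main}}

Until Section \ref{converse} we assume that $g$ is geodesically equivalent to $F=|\cdot|_{\bar g}$. Put
$$\mu=|v|_{\bar g}\,\det L .$$
By \eqref{L} and \eqref{PsiD},
\begin{equation}\label{muPsi}
\mu\,\Psi(p)(z)=p(L^{-1}z)\qquad\text{for } z\in D .
\end{equation}
Let $S=L^{-1}/\det L$, so that $\bar g=g(S\cdot,\cdot)$, and let $P$ be the orthogonal projection of $D_x$ to $v^\perp$. The Hessian of $F$ at $v$ is $|v|_{\bar g}^{-1}\bigl(S-|v|_{\bar g}^{-2}\,Sv\otimes Sv\bigr)$. It kills $v$ and sends $S^{-1}z$ to $z/|v|_{\bar g}$ if $z\perp v$. Therefore, on $v^\perp$,
\begin{equation}\label{Rinv}
R(v)^{-1}=\mu\,PLP,\qquad \det R(v)^{-1}=\mu^{m+1}.
\end{equation}
For the second formula we used $\det(PLP)=\det L\cdot g(L^{-1}v,v)=\mu^2$.

By Lemma \ref{integrals}, the function $\mu$ and the eigenvalues of $PLP$ are constant along geodesics. So for every $t$ the function
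\begin{equation}\label{It}
I_t=\det(t-PLP)=g\bigl(\mathrm{adj}(t-L)\,v,v\bigr)
\end{equation}
is an integral. It extends to $T^*M$ as a quadratic form in $p$.

\subsubsection{Brackets near a generic point}

A point is \emph{generic} if the number of distinct eigenvalues of $L$ is constant near it. Generic points form an open dense set $M^0$. In this and the next two subsections we work in a small connected open set $W\subset M^0$.

Let $\lambda_1,\dots,\lambda_N$ be the distinct eigenvalues of $L$ on $W$, and $E_1,\dots,E_N$ the eigenbundles. Choose an orthonormal frame $X_a$ adapted to them. We write $a\in i$ if $X_a\in E_i$, and put
$$h_i=\tfrac12\sum_{a\in i}u_a^2,\qquad \rho_i=\prod_{j\ne i}|\lambda_i-\lambda_j| .$$

\begin{Lemma}\label{brackets}
If $E_i$ has rank at least two, then $\lambda_i$ is constant. For $a\in i$ and $b\notin i$, the bracket $[X_b,X_a]$ is a section of $D$, say $\sum_eC_{ba}^eX_e$. Moreover, for $b\notin i$,
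\begin{equation}\label{conf}
X_b\lambda_i=0,\qquad \sum_{a,e\in i}C_{ba}^e\,u_au_e=-h_i\,X_b\log\rho_i .
\end{equation}
\end{Lemma}

{\bf Proof.} A multiple eigenvalue of $L$ is an eigenvalue of $PLP$ for every $v$. So it is constant along all normal geodesics, and its differential vanishes on $D$. Since $D$ is bracket-generating, it is constant.

Dividing \eqref{It} by the constant factors which come from the multiplicities, we see that $\prod_j(t-\lambda_j)\cdot\sum_ih_i/(t-\lambda_i)$ is an integral. Differentiate it along the flow, divide by $\prod_j(t-\lambda_j)$ and take the residue at $t=\lambda_i$. This gives
$$\dot h_i=\sum_{j\ne i}\frac{\dot\lambda_jh_i+\dot\lambda_ih_j}{\lambda_i-\lambda_j},
\qquad\text{where}\qquad
\dot h_i=\sum_{a\in i,\ b\notin i}u_au_b\,p([X_b,X_a])$$
by \eqref{udot}, and $\dot\lambda_j=\sum u_bX_b\lambda_j$. This is an identity between cubic forms in $p$. The right-hand side of the first formula depends on $p_{|D}$ only, so $[X_b,X_a]\in D$ for $a\in i$, $b\notin i$. Taking $v\in E_j$ with $j\neq i$, we get $X_b\lambda_i=0$ for $b\in j$. Finally, compare the terms which are quadratic in the $u_a$, $a\in i$, and linear in $u_b$, $b\in j$. We obtain $\sum_{a,e\in i}C_{ba}^eu_au_e=h_iX_b\lambda_j/(\lambda_i-\lambda_j)$, which is the second formula in \eqref{conf}. \qed

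\subsubsection{The Lie algebra generated by an eigenbundle}

Let $\cL_i$ be the Lie algebra generated by the sections of $E_i$, and $\cE_i(x)\subset T_xM$ the space of values of its elements at $x$.

\begin{Lemma}\label{key}
For every ample $p\in\Sigma_x$, $x\in W$, and every $z\in\cE_i(x)$ we have $p(z)=\lambda_i\,\mu\,\Psi(p)(z)$.
\end{Lemma}

{\bf Proof.} If $E_i$ has rank one, then $\cE_i=E_i$ and this is \eqref{muPsi}. Otherwise $\lambda_i$ is a constant $c$. By continuity we may assume that the $E_i$-component of $v(p)$ is not zero. Take a window in $W$ ending at $p$, so small that the $E_i$-component of $w$ is never zero. On $U\times V$ we have the function $\mu=\mu(p)=\mu(q)$. Consider the following 1-form on $V$, which depends on the parameter $y$:
$$\theta=d_x\ell-c\,\mu\,d_x\bar\ell .$$
Let $\mathcal Z$ be the space of vector fields on $V$ which are annihilated by $\theta$ for all $y\in U$. By \eqref{first} and \eqref{muPsi}, it contains the sections of $E_i$. It remains to show that $\mathcal Z$ is a Lie algebra.

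Let $z$ be the value at $x$ of a field from $\mathcal Z$. We claim that, at any point $(y,x)$,
\begin{equation}\label{claim}
d_x\bar\ell(z)=0\quad\Longrightarrow\quad d_x\mu(z)=0 .
\end{equation}
Differentiate the identity $\theta(z)=0$ with respect to $y$ in a direction $Y\in D_y$. The term with $Y\mu$ drops out because $d_x\bar\ell(z)=0$, and we get
$$H(Y,z)=c\,\mu\,\bar H(Y,z).$$
Let $w'\in w^\perp\subset D_y$ be the derivative of $w$ as $x$ moves in the direction $z$. By \eqref{first} and \eqref{PsiD}, now used at the end $y$, we have $H(Y,z)=-g(w',Y)$ and $\bar H(Y,z)=-g(R(w)w',Y)$. Hence $w'=c\mu R(w)w'$. By \eqref{Rinv} this means that $(L-c)w'$ is a multiple of $w$.

The vector $(L-c)w'$ is orthogonal to $E_i$, whereas $w$ is not. So $(L-c)w'=0$. Consequently $\bar g(w,w')$ is a multiple of $g(w,w')=0$. Since $\mu=|w|_{\bar g}\det L(y)$ and $y$ is fixed, $d_x\mu(z)=0$. This proves \eqref{claim}.

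By \eqref{claim}, the 2-form $d_x\mu\wedge d_x\bar\ell$ vanishes on pairs of fields $Z,Z'\in\mathcal Z$. Therefore
$$\theta([Z,Z'])=-d\theta(Z,Z')=c\,(d_x\mu\wedge d_x\bar\ell)(Z,Z')=0 ,$$
that is, $[Z,Z']\in\mathcal Z$. \qed

\begin{Lemma}\label{triple}
$[E_i,E_j]\subset E_i\oplus E_j$ for $i\ne j$.
\end{Lemma}

{\bf Proof.} Write $\sigma_a=1/\lambda_i$ for $a\in i$. Apply the second equation of \eqref{lift} to the lift $\Psi(p)$ and to $Z=X_a$, where $a\in i$. Multiply it by the integral $\mu$ and subtract $\sigma_a$ times \eqref{udot}. The terms with $b\in i$ cancel by Lemma \ref{key}. By \eqref{muPsi}, what remains is
$$\sum_{b\notin i}\sum_eC_{ba}^e(\sigma_e-\sigma_a)\,u_bu_e=u_a\dot\sigma_a-\frac{\det L}{2}\sum_bu_b^2\,X_a\Bigl(\frac{\sigma_b}{\det L}\Bigr).$$
This is an identity between quadratic forms in $u$. Let $a,b,e$ belong to three different eigenbundles. The monomial $u_bu_e$ does not occur on the right, so
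$$C_{ea}^b(\sigma_b-\sigma_a)=C_{ab}^e(\sigma_e-\sigma_a).$$
The same holds after a cyclic permutation of $a,b,e$. Multiply the three relations. The products of the differences of the $\sigma$'s on the two sides are nonzero and have opposite signs. Hence $C_{ab}^eC_{be}^aC_{ea}^b=0$. By the same relations, if one of these three numbers is zero then all are. \qed

\subsubsection{Splitting}

The next lemma will be used twice, so we state it for any decomposition of $D$. The spaces $\cL_j$ and $\cE_j(x)$ are defined as above.

\begin{Lemma}\label{split}
Suppose that on an open set $D$ is a direct sum of smooth subbundles $E_j$ with $[E_i,E_j]\subset E_i\oplus E_j$ for $i\ne j$. Suppose that at each point $x$ there are operators $T_j$ on $\cE_j(x)$, with pairwise disjoint spectra, such that $\mu\Psi(p)(z)=p(T_jz)$ for all $z\in\cE_j(x)$ and all ample $p\in\Sigma_x$. Then every point has a neighbourhood $\prod_jN_j$ on which $\cE_j=TN_j$.
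\end{Lemma}

{\bf Proof.} The Jacobi identity and induction on the length of brackets show that $[E_i,\cL_j]\subset E_i+\cL_j$ for $i\neq j$. Hence for each set $\mathcal J$ of indices, $\sum_{j\in\mathcal J}\cL_j$ is the Lie algebra generated by $\bigoplus_{j\in\mathcal J}E_j$. In particular $\sum_j\cE_j(x)=T_xM$.

This sum is direct. Indeed, if $\sum z_j=0$ with $z_j\in\cE_j(x)$, then $p(\sum T_jz_j)=0$ for all ample $p$. Such covectors span $T^*_xM$, so $\sum T_jz_j=0$. Thus the kernel of the summation map $\bigoplus\cE_j(x)\to T_xM$ is invariant under $\bigoplus T_j$. It is then invariant under the projections to the summands, which are polynomials in this operator. So the kernel is zero.

The dimensions of the $\cE_j(x)$ are lower semicontinuous and add up to $n$, so they are locally constant. For each $i$, the distribution $\bigoplus_{j\ne i}\cE_j$ is involutive. Choose a local submersion $x_i$ whose fibres are its leaves. Together the maps $x_i$ form the required chart. \qed

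\begin{Prop}\label{generic}
Every generic point has a neighbourhood $N_1\times\dots\times N_N$ on which $E_j$ is a bracket-generating distribution on $N_j$, the eigenvalue $\lambda_j$ is a function on $N_j$, and
\begin{equation}\label{LCform}
g=\sum_j\rho_j\,\hat g_j ,
\end{equation}
where $\hat g_j$ is a metric on $(N_j,E_j)$. If $\dim N_j>1$, then $\lambda_j$ is constant.
\end{Prop}

{\bf Proof.} By Lemmas \ref{key} and \ref{triple}, Lemma \ref{split} applies with $T_j=\lambda_j^{-1}\mathrm{Id}$. In the resulting coordinates, $h_i$ is a quadratic form on $T^*N_i$ whose coefficients might depend on all variables.

Let $a\in i$ and $b\in j\neq i$. The derivative of the coefficients of $X_a$ along $X_b$ is the $TN_i$-component of $[X_b,X_a]$, that is, $\sum_{e\in i}C_{ba}^eX_e$. So \eqref{conf} says that $\lambda_i$ and the coefficients of $\rho_ih_i$ are annihilated by $E_j$. They are then annihilated by $\cL_j$, so they do not depend on $x_j$. The form $\rho_ih_i$ on $T^*N_i$ defines $E_i$ and $\hat g_i$. If $\dim N_j>1$, then $E_j$ has rank at least two, and Lemma \ref{brackets} applies. \qed

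\medskip
For $D=TM$, formula \eqref{LCform} is the normal form of Levi-Civita. His theorem \cite{LC} states also that all Riemannian pairs of this form are geodesically equivalent.

\subsubsection{Nonholonomic eigenvalues do not collide}

At a generic point, call $\lambda_j$ \emph{nonholonomic} if the number $r_j=\dim N_j-\mathrm{rank}\,E_j$ is positive. Such an eigenvalue is multiple, hence locally constant.

\begin{Lemma}\label{nocollision}
The nonholonomic eigenvalues $c_1,\dots,c_k$ and the corresponding numbers $r_j$ are the same at all generic points. Each $c_i$ is an eigenvalue of $L$ of constant multiplicity on the whole of $M$.
\end{Lemma}

{\bf Proof.} For ample $p$, let $Q_p(t)$ be the characteristic polynomial of the restriction of $\mu A_p$ to $D_x^\perp$. It depends smoothly on $p\in\cA$. Over a generic point, Lemma \ref{key} gives $\mu\Psi(p)=p/\lambda_j$ on $TN_j$, and $\mu$ depends on $p_{|D}$ only. Hence $Q_p=\prod_j(t-1/\lambda_j)^{r_j}$ there.

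So the differential of $p\mapsto Q_p$ vanishes on a dense subset of $\cA$, and $Q_p$ is locally constant on $\cA$. Every point $x_0\in M$ carries an ample covector. Therefore $x_0$ has a neighbourhood at all of whose generic points the polynomial $\prod_j(t-1/\lambda_j)^{r_j}$ is the same. As $M$ is connected and $M^0$ is dense, the first claim follows.

Fix $c=c_i$, and let $r$ be the minimum of $\dim\ker(L-c)$ over $M$. It is attained on an open set, hence at a generic point, so $r\ge2$. The polynomial $I_t$ is divisible by $(t-c)^{r-1}$ at every point. Let $N$ be the value of the quotient at $t=c$. This is a quadratic integral. Where $\dim\ker(L-c)=r$, it is a nonzero multiple of the squared length of the component of $v$ in $\ker(L-c)$. Where $\dim\ker(L-c)>r$, it vanishes on the whole fibre.

Suppose that $\dim\ker(L-c)>r$ at a point $y$, and take a window with $y\in U$. All geodesics starting from $y$ have $N=0$. Assume that $\dim\ker(L-c)=r$ at some generic $x\in V$. Then the last piece of the geodesic from $y$ to $x$ is constant in the factor $N_j$ of Proposition \ref{generic} which corresponds to $c$. Since $E_j\neq TN_j$, a constant nonzero covector on $N_j$ annihilating $E_j$ is an abnormal lift of this piece. This is impossible for an ample segment.

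So $N$ vanishes over $V\cap M^0$, and hence over $V$. By Lemma \ref{continuation}, $N\equiv0$, which contradicts the definition of $r$. \qed

\medskip
We can now obtain \eqref{glue} near an arbitrary point. By Lemma \ref{nocollision}, the spaces $D_i=\ker(L-c_i)$, $i=1,\dots,k$, and their common orthogonal complement $D_0$ are smooth subbundles of $D$ over all of $M$. Over $M^0$ we have, by Proposition \ref{generic} and Lemma \ref{key}:
\begin{itemize}
\item $[D_0,D_0]\subset D_0$, and $[D_i,D_j]\subset D_i\oplus D_j$ for $0\le i<j\le k$;
\item $p(Z)=c_i\mu\Psi(p)(Z)$ for all $Z$ in the Lie algebra generated by $D_i$, $i\ge1$.
\end{itemize}
By continuity these relations hold on $M$. So Lemma \ref{split} applies everywhere, with $T_0=L^{-1}_{|D_0}$ and $T_i=c_i^{-1}\mathrm{Id}$. It gives local decompositions $M_0\times\dots\times M_k$ with $D_0=TM_0$ and $D_i\subset TM_i$.

Near a generic point, $M_0$ is the product of the $N_j$ with $r_j=0$, and each $M_i$, $i\geq1$, is one of the remaining $N_j$. For the latter, $\rho_j$ is a constant multiple of $|\det(L_0-c_i)|$, where $L_0=L_{|D_0}$; here we use that multiple eigenvalues are locally constant. Hence \eqref{LCform} shows the following near generic points.
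\begin{itemize}
\item The metric $g_0=g_{|D_0}$ and the operator $L_0$ depend only on the point of $M_0$.
\item The quadratic form on $T^*M_i$ dual to $g_{|D_i}/|\det(L_0-c_i)|$ depends only on the point of $M_i$.
\item The pair $(g_0,L_0)$ has Levi-Civita's form, since the extra factors $|\lambda_j-c_i|$ in $\rho_j$ can be absorbed in $\hat g_j$. So it defines geodesically equivalent Riemannian metrics.
\end{itemize}
Each of these conclusions is expressed by differential equations, so it holds at all points. This proves \eqref{glue}. The last sentence of Theorem \ref{main} follows from Lemma \ref{nocollision}.

\subsubsection{Glued pairs have common geodesics}\label{converse}

Consider a metric $g_0+\sum f_ig_i$, where the $f_i$ are positive functions on $M_0$. Its Hamiltonian is $h_0+\sum h_i/f_i$, where $h_i$ is now the Hamiltonian of $g_i$, and each $h_i$ with $i\ge1$ is conserved. Hence its normal geodesics are exactly the curves
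$$\bigl(x_0(t),\gamma_1(s_1(t)),\dots,\gamma_k(s_k(t))\bigr),$$
where the $\gamma_i$ are unit speed normal $g_i$-geodesics and $(x_0,s_1,\dots,s_k)$ is a geodesic of the Riemannian metric $g_0+\sum f_i\,ds_i^2$ on $M_0\times\R^k$.

Both metrics of a glued pair are of this type, with the same $g_i$. Up to a constant factor, the two corresponding Riemannian metrics are related by \eqref{L} with the operator $L_0\oplus c_1\oplus\dots\oplus c_k$. Near generic points they have Levi-Civita's form, because $(g_0,L_0)$ does. So they are geodesically equivalent there, and by continuity everywhere. Hence $g$ and $\bar g$ have the same normal geodesics. Theorem \ref{main} is proved.

\subsection{Proof of Corollaries 1, 2, 3, 4}

{\bf Proof of Corollary \ref{cor1}.} The metrics $\sum g_j$ and $\sum a_jg_j$ are clearly affine equivalent. Conversely, for affine equivalent metrics both $|v|_{\bar g}$ and $\mu$ are integrals, so $\det L$ is constant. Near a generic point the $\lambda_j$ are functions of different variables, so each of them is constant. Thus the coefficients of the characteristic polynomial of $L$ have zero differential on $M^0$, and are constant on $M$. All points are therefore generic, and the $\rho_j$ in \eqref{LCform} are constants. \qed

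\medskip
{\bf Proof of Corollary \ref{cor2}.} If the metrics are conformal, $L$ has a single eigenvalue of multiplicity $m\ge2$, which is constant by Lemma \ref{brackets}. If $D$ is nonholonomic, then $k\ge1$. If $L$ is scalar at one point, then $c_1$ has multiplicity $m$ there. By Lemma \ref{nocollision}, $L=c_1\mathrm{Id}$ on $M$. \qed

\medskip
{\bf Proof of Corollary \ref{cor3}.} Again $k\ge1$. If $\bar g$ is not a constant multiple of $g$, then $D_1\ne D$. So \eqref{glue} is a nontrivial product decomposition of $D$ near every point. \qed

\medskip
{\bf Proof of Corollary \ref{cor4}.} Suppose that $g$ is not rigid. Then $D_1\ne D$, and Theorem \ref{main} gives two complementary foliations of $M$ of positive dimension. The first, $\mathcal F$, is tangent to the local factors $M_1$. The second, $\mathcal F'$, is tangent to the product of the other factors. The metric $g_1=g_{|D_1}/|\det(L_0-c_1)|$ is globally defined and makes the leaves of $\mathcal F$ sub-Riemannian manifolds. In a product chart, sliding along $\mathcal F'$ preserves $D_1$ and $g_1$.

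Cover $M$ by finitely many relatively compact parts of product charts. There is $\varepsilon>0$ such that, for $x$ in such a part, the ball $B(x)$ of radius $\varepsilon$ in the leaf of $\mathcal F$ lies in the chart. Sliding $x$ to $x'$ along $\mathcal F'$ then maps $B(x)$ onto $B(x')$. Since the radius is preserved, $B(x)$ can be slid along any path in a leaf of $\mathcal F'$.

The balls are open in the leaves, so any path in a leaf of $\mathcal F$ is a finite concatenation of paths lying in such balls. It follows that any two paths with a common origin, one along $\mathcal F$ and one along $\mathcal F'$, are the sides of a rectangle whose coordinate lines lie in the leaves of the two foliations. In other words, $T\mathcal F'$ is an integrable Ehresmann connection for $\mathcal F$. By \cite{Ka,BH}, the universal cover of $M$ is then the product of the universal covers of a leaf of $\mathcal F$ and a leaf of $\mathcal F'$. This contradicts the assumption. \qed

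\subsection{Proof of Theorem \ref{finsler}}

If $F=\kappa|\cdot|_g+\beta$ with $\beta$ closed, and $p$ is a normal lift for $g$, then $\kappa p+\beta$ is a normal lift for $F$. Conversely, let $g$ be geodesically equivalent to $F$.

By \eqref{udot}, replacing $p$ by $p+\eta$ with $\eta\in D_x^\perp$ keeps $v$ and adds $J_\eta v$ to $\dot u$. This has the following consequence:
\begin{equation}\label{Kinv}
\text{a smooth integral which depends only on $x$ and $v$ is invariant under $K_x$.}
\end{equation}
We first show that $G=F-\kappa|\cdot|_g$ is linear on each $D_x$, for a suitable constant $\kappa$.

\medskip
{\it The transitive case.} By Lemma \ref{integrals} and \eqref{Kinv}, the coefficients of the characteristic polynomial of $R(v)$ do not depend on $v$ for a dense set of $x$, and hence for all $x$. They are integrals which depend only on $x$, so they are constants. Let $\kappa$ be the smallest eigenvalue of $R$.

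The Hessian of $G_{|D_x}$ is nonnegative, so $G_{|D_x}$ is the support function of a compact convex set $B$. The gradient of $G$ maps the unit sphere onto $\partial B$. Its rank is at most $m-2$, because $R(v)-\kappa$ is degenerate. So $\partial B$ has zero $(m-1)$-dimensional measure, and $B$ lies in a hyperplane. Since $G$ is differentiable at the normal vector of this hyperplane, $B$ is a point. Thus $G_{|D_x}$ is linear.

\medskip
{\it The contact case.} Here $D^\perp$ is locally spanned by one covector field $\eta$, and $J=J_\eta$ is invertible. Write the second equation of \eqref{lift} for the lift $\Psi(p)$ and $Z=X_a$, and differentiate it with respect to $p$ in the direction $\eta$. We obtain $R(v)J_\eta v=J_{A_p\eta}\,v$ for ample $p$. By density, for all unit $v$,
$$R(v)Jv=\kappa(x,v)\,Jv$$
with a smooth function $\kappa$. It is an integral by Lemma \ref{integrals}, so by \eqref{Kinv} it is invariant under $e^{sJ}$.

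Fix $x$, and let $\nabla$ be the gradient on $D_x$. The last formula shows that $b(v)=\nabla F(v)-\kappa(x,v)\,v$ is invariant under the closure $\mathbb T$ of the group $\{e^{sJ}\}$. Let $\tilde F$ be the average of $F_{|D_x}$ over $\mathbb T$. Since $J$ is invertible, the average of the operators $\tau\in\mathbb T$ is zero. Hence, on the unit sphere, $\nabla\tilde F(v)$ is the average of $\tau^{-1}(\kappa\,\tau v+b(v))$, which equals $\kappa v$. So $\tilde F$ is constant on the sphere, and $\kappa=\tilde F(v)$ does not depend on $v$. Being an integral, $\kappa$ is a constant.

Now $\nabla G=b$ is invariant under $e^{sJ}$. Therefore the vector field $e^{-sJ}\nabla G(v)$ is the gradient of $G(e^{sJ}v)$. Differentiating in $s$, we see that $J\nabla G$ is a gradient. So $J\circ\mathrm{Hess}\,G$ is symmetric, which means that $\mathrm{Hess}\,G$ anticommutes with $J$ and has zero trace. Thus $G$ is harmonic on $D_x\setminus\{0\}$ and homogeneous of degree one. Hence it is linear.

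\medskip
In both cases $G$ is a smooth section of $D^*$, and $\kappa>0$ because $F(v)+F(-v)>0$. In a window, by \eqref{first} and \eqref{PsiD}, the differential of the function $\bar\ell(y,\cdot)-\kappa\,\ell(y,\cdot)$ on $V$ restricts to $G$ on $D$. Every point lies in such a set $V$. Two functions with this property differ locally by a constant, since $D$ is bracket-generating. So their differentials fit together into a closed 1-form $\beta$ on $M$ with $\beta_{|D}=G$.

If the equivalence is affine, then $\beta(v)$ is an integral. By \eqref{Kinv}, it is a $K_x$-invariant linear function on $D_x$. Under either assumption this gives $\beta_{|D}=0$. A closed form which vanishes on a bracket-generating distribution is zero. Theorem \ref{finsler} is proved.

\end{document}
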